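\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\tn}{tn}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\title[The polygonal Faber--Krahn inequality in constant curvature]{The polygonal Faber--Krahn inequality in the hyperbolic plane and on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that the regular geodesic $n$-gon is the unique minimizer of the first Dirichlet eigenvalue among simple hyperbolic polygons of given area with at most $n$ sides. The same holds on the unit sphere for every area less than $2\pi$. The result covers all $n\ge3$ and does not assume convexity. The proof also gives the Euclidean theorem of Li and Wang, without scaling, conformal maps or numerical estimates. A second variation and a reflection argument reduce a mixed eigenvalue problem on convex cells to right triangles. The required convexity in the apex angle follows by inserting one period of the ground state of a narrow triangle into that of a wider one.
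\end{abstract}
\maketitle

\section{Introduction}

P\'olya and Szeg\H{o} \cite{PS} conjectured that the regular $n$-gon has the least first Dirichlet eigenvalue among plane $n$-gons of the same area. This was recently proved by Li \cite{Li} and Wang \cite{W1}. The Faber--Krahn inequality for the disk holds equally in the hyperbolic plane and on the sphere \cite[Chapter IV]{Ch}. We show that its polygonal version extends to these surfaces too.

Let $\mathbb M$ be the complete simply connected surface of curvature $K\in\{-1,0,1\}$. Lines and segments are geodesic. A \emph{simple polygon} is a bounded domain whose boundary is a simple closed curve made of finitely many segments. When $K=1$ we require its sides to be shorter than $\pi$ and its area to be less than $2\pi$; it need not lie in a hemisphere. We write $|P|$ for the area and $\lambda_1(P)$ for the first Dirichlet eigenvalue of the Laplace--Beltrami operator. If $P$ has at most $n$ sides, there is a convex regular $n$-gon of area $|P|$, since $|P|<(n-2)\pi$ when $K=-1$.

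\begin{theorem}[Polygonal Faber--Krahn inequality in constant curvature]\label{main}
Let $n\ge3$, let $P\subset\mathbb M$ be a simple polygon with $k\le n$ sides, and let $R$ be the regular $n$-gon of the same area. Then
\begin{equation}\label{FK}
 \lambda_1(P)\ge\lambda_1(R),
\end{equation}
with equality if and only if $P$ is congruent to $R$. For $j\ge k$, let $A_j$ be the area of the regular $j$-gon with first eigenvalue $\lambda_1(P)$. If $k<n$, then $A_{n-1}>A_n$ and
\begin{equation}\label{corr}
 |P|\ge A_n+(n-k)(A_{n-1}-A_n),
\end{equation}
with equality if and only if $P$ is a regular $(n-1)$-gon.
\end{theorem}

For $K=0$, multiplying \eqref{corr} by $\lambda_1(P)$ gives the optimal linear correction in \cite[Theorem 1.1]{Li}. Bogosel, Bucur and Fragal\`a \cite{BBF} proved the Euclidean inequality for torsional rigidity, and Wang \cite{W1,W2} treated Sobolev quotients, Robin conditions, the $p$-Laplacian and stability, all in the Euclidean plane. In the hyperbolic plane, Karp and Peyerimhoff \cite{KP} showed that the regular polygon minimizes $\lambda_1$ among triangles of given perimeter and among quadrilaterals in a given disk. Barnard, Hadjicostas and Solynin \cite{BHS} proved polygonal inequalities there for the conformal radius. We know of no earlier proof of \eqref{FK} for $K\ne0$.

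A \emph{cell} is a convex polygon $V$ with a distinguished side $CF$, its \emph{base}. The other sides, and the vertices other than $C$ and $F$, are \emph{free}. Let $\mu(V)$ be the first eigenvalue with the Dirichlet condition on the base and the Neumann condition on the free sides. Let $\beta_C,\beta_F$ be the base angles and $\tau$ the sum of the exterior angles at the free vertices. The \emph{opening} of $V$ is
\begin{equation}\label{GB}
 \gamma(V)=\pi-\tau=\pi-\beta_C-\beta_F+K|V|,
\end{equation}
where the second equality is the Gauss--Bonnet formula. The opening of a triangle is its apex angle.

Write $\sn r$ for $\sinh r$, $r$, $\sin r$ when $K=-1,0,1$, and put $\cs=\sn'$ and $\tn=\sn/\cs$. By a \emph{right triangle} we mean a set given in polar coordinates about its apex $O$ by
\[
 T(\theta,h)=\{0<\varphi<\theta,\ r<\rho(\varphi)\},\qquad
 \tn\rho(\varphi)=\frac{\tn h}{\cos\varphi},\qquad 0<\theta\le\frac\pi2,
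\]
with $h<\pi/2$ if $K=1$. Its base is the side opposite $O$. If $K=-1$, we allow the hypotenuse to end at an ideal vertex. The regular $n$-gon $R$ consists of $2n$ copies of a right triangle $T_R$ with $\theta=\pi/n$, and $\mu(T_R)=\lambda_1(R)$ by symmetry.

The proof has three parts. Proposition~\ref{support} gives a linear lower bound for the area of a right triangle in terms of $\theta$, at fixed eigenvalue, which is attained only by $T_R$. Proposition~\ref{cells} extends such a bound to all cells. Lemma~\ref{partition} divides $P$ into cells that satisfy the opposite bound. This plan is that of \cite{BBF,Li,W1,W2}, and it goes back to Solynin and Zalgaller \cite{SZ}. Working with area at fixed eigenvalue follows \cite{W2}. The proofs of the first two parts in \cite{Li,W1} use dilations, affine maps and the Schwarz--Christoffel formula, which are not available when $K\ne0$. We replace them by Lemmas~\ref{mirror} and~\ref{index} and by the construction in Section~\ref{sec:support}. The latter was suggested by Dowker's exchange of sides between two circumscribed polygons \cite{Do}.

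Ground states are taken positive. We use the standard corner expansions \cite{Gr}, which in $\mathbb M$ follow by separation of variables and may be differentiated. At a corner of angle $\omega$, a ground state has exact order $r^{\pi/\omega}$ between two Dirichlet sides, and $r^{\pi/(2\omega)}$ between a Dirichlet side and a Neumann side. At a convex corner between Neumann sides it is a constant plus $O(r^{1+\epsilon})$. In Fermi coordinates $(s,t)$ along a line, $s$ is arclength on the line and $t$ is signed distance from it.

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
The case $n=3$ is proved in Appendix~\ref{app}. Let $n\ge4$ and $\lambda=\lambda_1(R)$, and take $a,b$ from Proposition~\ref{support}. Then $|P|=2n|T_R|=2\pi a-2nb$. Put $b_0=2b/a$ and $c=(2\pi-kb_0)/|P|$, so that $c\ge1/a>\max(K,0)$. Lemma~\ref{partition} divides $P$ into cells $V_j$ with bases on $\partial P$ and
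\[
 |V_j|\le a\gamma(V_j)-2b .
\]
By Propositions~\ref{cells}(i) and~\ref{support}, either $\mu(V_j)>\lambda$, or $V_j$ is an isosceles triangle made of two copies of $T_R$ and $\mu(V_j)=\lambda$. The ground state $u$ of $P$ is a test function on each cell. Summing the Rayleigh inequalities proves \eqref{FK}.

\emph{Equality.} If $\lambda_1(P)=\lambda$, then $\mu(V_1)=\lambda$ and $u$ is a ground state of $V_1$. So $V_1$ is a central triangle of a copy $R'$ of $R$, and $u$ agrees there with a ground state of $R'$. By analyticity they agree on the component of $P\cap R'$ containing $V_1$. Both therefore vanish on the boundary of this component, which must lie in $\partial P\cap\partial R'$. Hence $P=R'$.

\emph{Fewer sides.} By \eqref{FK} and domain monotonicity, $A_j$ exists for each $j\ge k$. Also $|P|\ge A_k$, with equality only if $P$ is regular. For $j>k$, apply Proposition~\ref{support} to the regular $j$-gon of area $A_j$, and let $b_j>0$ be the resulting constant $b$. It gives $A_i>A_j+2(j-i)b_j$ for $i=j\pm1$. Thus $A_{j-1}-A_j>2b_j>A_j-A_{j+1}$. Adding the differences from $j=k+1$ to $n$ proves \eqref{corr} and its equality case.
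\end{proof}

\section{Reflection for a mixed boundary problem}

A \emph{bent triangle} is a quadrilateral $OCYF$ with an acute angle at the apex $O$, a reflex angle at $Y$ and a right angle at $F$. If $K=1$, its closure must lie in the open hemisphere centered at $O$. Its base is the broken line $CYF$, and $\mu$ is defined as for a cell.

\begin{proposition}[Fixed apex angle and area]\label{wedge}
Let $V$ be a triangle with $\beta_C+\beta_F<\pi$, or a bent triangle.
\begin{enumerate}
\item[(i)] If $V$ is a triangle and $\beta_C\ne\beta_F$, the isosceles triangle with the same apex angle and area has strictly smaller $\mu$.
\item[(ii)] If $\beta_F\ge\pi/2$, then $\mu(V)\ge\mu(T)$, where $T$ is the triangle with the same apex angle and area and with a right angle at $F$.
\end{enumerate}
\end{proposition}

We rotate a side about its midpoint, as Fragal\`a and Velichkov \cite{FV} do for Dirichlet triangles and Wang \cite[Section 4]{W2} does for Euclidean mixed triangles. The sign of the derivative comes from the following lemma. Its proof is an analytic form of mirror coupling \cite{AB,BB}.

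\begin{lemma}\label{mirror}
Let $V$ be a bent triangle, or a triangle $OCF$ with $\beta_C<\beta_F$ and $\beta_C+\beta_F<\pi$. In the second case put $Y=F$. Let $u$ be the ground state and $\sigma$ the reflection exchanging $C$ and $Y$. Then $|\nabla u(\sigma x)|\ge|\nabla u(x)|$ on the half of $CY$ next to $C$, with strict inequality near $C$.
\end{lemma}

\subsection{A family of reflections}

\begin{proof}
Let $\mathcal L$ be the three-dimensional space spanned by the functions $\sn t$, where $t$ is signed distance from a line. For $h,m\in\mathcal L$ the function $\ip hm=\nabla h\cdot\nabla m+Khm$ is constant. If $m$ changes sign, let $\sigma_m$ be the reflection in $\{m=0\}$. Then
\begin{equation}\label{refl}
 h(\sigma_mx)-h(x)=-2m(x)\ip mh/\ip mm .
\end{equation}
Let $h_C,h_F,h_1$ be the functions $\sn t$ of the lines $OC,OF,CY$, positive on their inner sides. For a bent triangle define $h_2$ in the same way from $YF$. The base is the subset of $\overline V$ where all $h_j\le0$, with $j=1$ or $j=1,2$. If $\gamma$ is the apex angle, then $\ip{h_C}{h_F}=-\cos\gamma$. Each line $\{h_j=0\}$ meets $OC$ at an acute inner angle, so $\ip{h_j}{h_C}<0$. If $\beta_F\ge\pi/2$, then $\ip{h_j}{h_F}\ge0$.

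Since $|OC|>|OY|$, the perpendicular bisector of $CY$ meets $OC$ at an interior point $Z$. When $K=1$ we have $|CZ|<\pi/2$, because $\beta_C$ is acute. We also have $|OF|<\pi/2$, because $\beta_C+\beta_F<\pi$ is equivalent to $|OC|+|OF|<\pi$ in a spherical triangle. Let $\mathcal C$ be the set of $m\in\mathcal L$ such that
\begin{enumerate}
\item[(a)] $m(Z)\ge0$, $m(O)\ge0$, and $\ip m{h_j}\ge0$ for each $j$;
\item[(b)] if $\gamma<\pi/2$, then $\ip m{h_C}\ge0$ or $\ip m{h_F}\le0$;
\item[(c)] if $\gamma\ge\pi/2$, then $\ip m{h_C}\ge0$ and $m(C)\le0$.
\end{enumerate}
Call $(x,y)\in\overline V\times\overline V$ \emph{ordered} if $x=y$, or if $y=\sigma_mx$ with $m\in\mathcal C$ and $m(x)<0$. Ordered pairs form a compact set. Fix one with $x\ne y$ and $x$ off the base. By \eqref{refl}, $h(y)-h(x)$ has the sign of $\ip mh$. In particular $y$ is off the base. We need three facts.

\emph{Fact 1. If $\gamma\ge\pi/2$, then $m\ge0$ on $OF$ and $m(C)<0$.} In Fermi coordinates along $CO$ with origin $C$, conditions (a) and (c) give
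\[
 m=A\cs t\,\sn(s-s_0)+\ip m{h_C}h_C,\qquad A\ge0,\quad 0\le s_0\le|CZ|.
\]
On $\overline V$ we have $s\ge0$, and $s<\pi$ if $K=1$. On $OF$ we have $s\ge|CO|$, so $m\ge0$ there. If $m(C)=0$, then $m\ge0$ on $\overline V$, contrary to $m(x)<0$.

\emph{Fact 2. If $x\in OF$, then $y\in OF$.} By Fact 1 we may assume $\gamma<\pi/2$. If $y\notin OF$, then $\ip m{h_F}>0$, and so $\ip m{h_C}\ge0$. The distance $r$ from $O$ satisfies
\[
 \sin^2\gamma\,\sn^2r=h_C^2+h_F^2+2\cos\gamma\,h_Ch_F .
\]
Hence $\sn r(y)>\sn r(x)$. But $m(O)\ge0$ gives $r(y)\le r(x)\le|OF|$, a contradiction.

\emph{Fact 3. If $\ip m{h_j}=0$ for some $j$, then $\ip m{h_C}>0$. If also $\beta_F<\pi/2$, then $y\notin OF$.} Use Fermi coordinates along $\{h_j=0\}$, with origin on $OC$ and with $s$ increasing towards $OF$. Then $m=A\cs t\,\sn(s-s_0)$, and $\ip m{h_C}$ has the sign of $A\cs s_0$.

Suppose $\beta_F\ge\pi/2$. Every value of $s$ on $\overline V$ is then taken on $OC$, so $m$ is negative somewhere on $OC$. By (a), it increases through zero at a point of $CZ$. Thus $A>0$ and $\cs s_0>0$.

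Suppose $\beta_F<\pi/2$, so that $V$ is a triangle on which $0\le s\le|CF|$. By (a), either $A>0$ and $0<s_0\le|CF|/2$, or $m(C)>0>m(F)$. The second case contradicts (c) if $\gamma\ge\pi/2$. If $\gamma<\pi/2$, all three angles are acute, so $\cs|CF|>0$. The second case then gives $\ip m{h_C}<0<\ip m{h_F}$, contrary to (b). In the first case $\ip m{h_C}>0$. The mirror cuts a triangle off the corner $C$, and its image has two vertices on $CF$ and one on $CZ$. This image meets $OF$ at most in $F$, so $y\notin OF$.

\smallskip
Suppose now that $y=O$, or that one of the legs $OC,OF$ contains exactly one of $x,y$. We claim that one of the two points can be moved so that the pair stays ordered and $d(x,y)$ has negative derivative. The moving point either starts at $O$ or leaves a leg in the normal direction.

If $y=O$, move it towards $x$. Here $\ip m{h_C}\le0$, so $\ip m{h_j}>0$ by Fact 3, and $m(O)>0$. If $\gamma<\pi/2$, then $d(y,Z)$ decreases and $h_F(y)\le h_F(x)$ persists, so (a) and (b) persist. If $\gamma\ge\pi/2$, then (c) forces $x\in OC$. The mirror stays perpendicular to $OC$ and moves towards $C$, so (a) and (c) persist.

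Let $y\ne O$. By Fact 2 there are three cases. In each we replace $m$ by a function that belongs to $\mathcal C$ for small $\varepsilon>0$.
\begin{itemize}
\item If $x\in OC$ and $y\notin OC$, use $m-\varepsilon h_C$. Here $\ip m{h_C}>0$, the values at $Z,O,C$ do not change, and the products with $h_j$ increase.
\item If $y\in OC$ and $x\notin OC$, use $m+\varepsilon h_C$. Here $\ip m{h_C}<0$, so $\gamma<\pi/2$ and $\ip m{h_F}\le0$. The product with $h_F$ decreases, and $\ip m{h_j}>0$ by Fact 3.
\item If $y\in OF$ and $x\notin OF$, use $m+\varepsilon h_F$. Either $\ip{h_F}{h_j}\ge0$, or $\ip m{h_j}>0$ by Fact 3, so (a) persists. Condition (b) persists because $\ip m{h_F}<0$. Condition (c) persists by Fact 1 and $\ip{h_F}{h_C}\ge0$.
\end{itemize}
Keep fixed the point that is off the leg, and reflect it in the new mirror. Differentiating \eqref{refl} shows that its image leaves the leg along the inward normal. The distance has negative derivative, because the fixed point lies strictly on the inner side of that leg. This proves the claim.

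Call $f\in C(\overline V)$ \emph{monotone} if $f(y)\ge f(x)$ for every ordered pair. Let $f\ge0$ be monotone, and solve $-\Delta v=f$ with the mixed boundary conditions. Then $v\ge0$ is continuous on $\overline V$, is $C^1$ off the base, and has $\nabla v(O)=0$. Suppose $v$ is not monotone. Put $g(t)=\int_0^te^{-r}\,dr/\cs r$. For small $\eta>0$, the function
\[
 v(y)-v(x)+\eta\,g\bigl(d(x,y)/2\bigr)
\]
has a negative minimum over ordered pairs. At the minimum, $x\ne y$ and $x$ is off the base. The motions in the claim do not change $v$ to first order. So $x$ and $y$ are both interior points, or both lie on the same open leg. In the latter case extend $v$ evenly across that leg, which is perpendicular to the mirror. The function
\[
 z\longmapsto v(\sigma_mz)-v(z)+\eta\,g\bigl(d(z,\{m=0\})\bigr)
\]
has a local minimum at $x$. It is strictly superharmonic there, since $f$ is monotone and $(g'\cs)'<0$. This contradiction shows that $v$ is monotone.

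Iterate from $f=1$. The normalized iterates converge uniformly to $u$, so $u$ is monotone. The bisector of $CY$ is the zero set of some $m\in\mathcal C$ with $m(C)<0$; for a bent triangle, evaluate $\ip m{h_2}$ at $Y$ to see that it is positive. Thus $u\circ\sigma\ge u$ in the triangle cut off at $C$. Both functions vanish on $CY$, which gives the gradient inequality. It is strict near $C$ because $u$ vanishes to higher order at $C$ than at $Y$.
\end{proof}

\subsection{Rotating a side}

\begin{proof}[Proof of Proposition~\ref{wedge}]
Let $V$ be as in Lemma~\ref{mirror}. Move the line $CY$ so that $C$ slides towards $O$ while the area and the lines of the other sides stay fixed. The outward normal velocity $w$ satisfies $w''+Kw=0$ and has mean zero on $CY$. It is therefore a positive multiple of $\sn s$, where $s$ is arclength from the midpoint towards $Y$. With $\int u^2=1$, Hadamard's formula and Lemma~\ref{mirror} give
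\[
 \mu'=-\int_{CY}|\nabla u|^2w\,ds<0 .
\]
The corners contribute nothing to this formula, since $|\nabla u|^2=o(1/r)$ at each of them.

For a triangle, $\beta_C+\beta_F$ is constant by \eqref{GB}, and the motion continues until $|OC|=|OF|$. If initially $\beta_F\ge\pi/2$, it passes through $\beta_F=\pi/2$. This proves (i), and (ii) for triangles.

For a bent triangle, use the projective chart centered at $O$, with $F$ on the first axis. The base has the form $\xi=\max(p_0,p+q\zeta)$ with $q>0$, and the motion decreases $q$. As the area is fixed, $p$ reaches $p_0$ while $q$ is still positive. At that moment the domain is a triangle with $\beta_F>\pi/2$. Comparison with dilates in the chart shows that $\mu$ is continuous there. The case of triangles completes the proof.
\end{proof}

\section{Comparison for convex cells}

Fix $\lambda>0$, with $\lambda>2$ if $K=1$, and put $Q_V(u)=\int_V(|\nabla u|^2-\lambda u^2)$.

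\begin{proposition}[From right triangles to cells]\label{cells}
Let $a,b>0$ and $aK<1$. Suppose that
\begin{equation}\label{H}
 |T|\ge a\theta-b\quad\text{for every right triangle $T=T(\theta,h)$ with }\mu(T)\le\lambda .
\end{equation}
Let $V$ be a cell with $\mu(V)\le\lambda$.
\begin{enumerate}
\item[(i)] We have $|V|\ge a\gamma(V)-2b$. Equality requires $V$ to be an isosceles triangle whose halves give equality in \eqref{H}.
\item[(ii)] Suppose $\beta_F\ge\pi/2$, and $|CF|\le\pi/2$ if $K=1$. Then $|V|\ge a\gamma(V)-b$, with strict inequality if $\mu(V)<\lambda$.
\end{enumerate}
\end{proposition}

Equality in \eqref{H} forces $\mu(T)=\lambda$, since otherwise we could decrease $h$.

\subsection{Moving two free vertices}

The free boundary of a cell is also optimized in \cite{BBF}, for Euclidean torsion. We use the following second variation.

\begin{lemma}\label{index}
Let $J=c_0|V|+c_1\beta_C+c_2\beta_F+c_3|CF|$ with $c_0>0$. Let $V$ be a cell with at least four sides, $\beta_C+\beta_F<\pi$ and $\mu(V)\le\lambda$. Arbitrarily close to $V$ there are cells with the same number of sides, with $\mu\le\lambda$, and with smaller $J$. They can be chosen to have the same base. If $\beta_F=\pi/2$, they can instead be chosen to have $\beta_F=\pi/2$.
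\end{lemma}

\begin{proof}
Let $S$ be a side joining two free vertices $N_1,N_2$. Moving $S$ inward decreases $J$, so we may assume $\mu(V)=\lambda$. Let $u$ be the ground state. At $N_j$, let $e_-,e_+$ be the unit tangents of the incoming and outgoing sides, and $\nu_-,\nu_+$ their outward normals. The quadratic form
\[
 B_j(d)=\tfrac12\bigl[(d\cdot e_-)(d\cdot\nu_-)-(d\cdot e_+)(d\cdot\nu_+)\bigr]
\]
has trace zero, so it vanishes on two perpendicular directions. Choose $d_j$ transversal to $S$ with $B_j(d_j)=0$.

Let $p\in\mathbb R^2$. On each of the three sides that contain $N_1$ or $N_2$, solve $w''+Kw=0$ with $w=p_jd_j\cdot\nu$ at $N_j$ and $w=0$ at any other endpoint. To preserve a right angle at $F$, impose $w'(F)=0$ instead if that endpoint is $F$. This is possible on the sphere because the length of that side is at most $\beta_C<\pi/2$. Replace each side by the line $\tn t=w(s)$, in its Fermi coordinates with $t$ increasing outward. Call the new cell $V_p$. The changes in $\beta_C$, $\beta_F$ and $|CF|$ are smooth odd functions of $p$, so they have no quadratic terms.

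Extend $u$ evenly across the free sides. Near a free vertex $N$, join the two extensions by applying an angular cutoff to $u-u(N)$. Let $f=1$ or $f=|\nabla u|^2-\lambda u^2$. Then
\begin{equation}\label{expand}
 \int_{V_p}f=\int_Vf+\int_{\partial V}fw\,ds+\sum_jf(N_j)B_j(p_jd_j)+o(|p|^2).
\end{equation}
Indeed, the signed difference of the domains consists of three strips over the sides and two small quadrilaterals at the $N_j$. Each quadrilateral has signed area $B_j(p_jd_j)+O(|p|^3)$, and $f$ is continuous at $N_j$. A strip has width $w+O(w^3)$, and $\partial_t(f\cs t)=0$ on its side. So the integral across the strip is $fw+o(|p|^2)$ for each $s$. Dominated convergence applies to the error divided by $|p|^2$. At $N_j$ we have $|\nabla f|=O(r^{\epsilon-1})$. At a fixed endpoint we have $|\nabla f|=O(r^{-2})$ and $|w|=O(|p|r)$. At a right angle at $F$, the function $f$ is smooth.

The quadratic terms in \eqref{expand} vanish by the choice of $d_j$. Choose $p\ne0$ so that the linear term of $Q_{V_p}(u)$ vanishes, and choose its sign so that the linear term of $J$ is nonpositive. Then $J(V_{\varepsilon p})\le J(V)+o(\varepsilon^2)$ as $\varepsilon\downarrow0$. For smooth $\psi$ supported near an interior point of $S$,
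\[
 Q_{V_{\varepsilon p}}(u+\varepsilon\psi)
 =\varepsilon^2\Bigl[2\int_Sw(u_s\psi_s-\lambda u\psi)\,ds+Q_V(\psi)\Bigr]+o(\varepsilon^2).
\]
If the integral over $S$ vanished for all such $\psi$, then $(wu_s)_s+\lambda wu=0$ on $S$. By transversality $w\not\equiv0$ on $S$. Integrate over a maximal interval on which $w\ne0$. At each end either $w=0$ or $u_s=0$, so $\int wu=0$, which is impossible. Hence a small multiple of some $\psi$ makes the bracket negative.

Finally, move the new side $S$ inward by $\delta\varepsilon^2$. This changes $Q$ by $O(\delta\varepsilon^2)$ and lowers $J$ by at least a constant times $\delta\varepsilon^2$. Take $\delta$ small and then $\varepsilon$ small.
\end{proof}

\subsection{Compactness and a bound on the sphere}

\begin{lemma}\label{compact}
Let $\delta>0$. Consider a sequence of cells with at most $m$ sides, bounded base lengths, $\mu\le\lambda$, $\gamma\ge\delta$ and $\beta_C+\beta_F\le\pi-\delta$. Up to isometries, a subsequence converges to a cell with at most $m$ sides or, if $K=1$ and the base lengths tend to $\pi$, to a lune. The limit has $\mu\le\lambda$. Areas and base lengths converge, and the base angles are lower semicontinuous.
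\end{lemma}

\begin{proof}
For $X\in V$, the triangle $CXF$ has base angles of sum at most $\pi-\delta$. By \eqref{GB} its apex angle is at least $\delta$. By trigonometry, the diameters are bounded, and they tend to zero if the base lengths do.

Let $H$ be the largest distance from the base line in $V$, and suppose $H\to0$. In Fermi coordinates along the base, the metric is Euclidean up to a factor $1+o(1)$. The free sides, traversed from $C$ to $F$, have directions in $[-\beta_F-o(1),\beta_C+o(1)]$. Parallel coordinate lines of direction $\beta_C+\delta/2$ can therefore enter $V$ only through the base. The one-dimensional Poincar\'e inequality on these lines gives $\mu\ge c(\delta)H^{-2}$, a contradiction.

So the heights and base lengths are bounded below, and a subsequence converges to a convex set with interior. Angles of convex sets are lower semicontinuous. The cells are uniformly Lipschitz, so their normalized ground states have a weak limit of unit $L^2$ norm that vanishes on the base. This gives $\mu\le\lambda$.
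\end{proof}

\begin{lemma}\label{lune}
Let $K=1$, $0<\beta<\pi/2$ and $\nu=\pi/(2\beta)$. If a cell has $\beta_C\le\beta$, $\beta_F\le\pi/2$ and $|V|\le\beta$, then $\mu(V)\ge\nu(\nu+1)$.
\end{lemma}

\begin{proof}
Use polar coordinates at $C$, with $\varphi=0$ on the base. The function $z=\sin^\nu r\sin\nu\varphi$ solves $-\Delta z=\nu(\nu+1)z$. If $|CF|\le\pi/2$, then $r\le\pi/2$ in $V$. Since $0\le\cot\nu\varphi\le\cot\varphi$, the vector $\nabla z$ is a nonnegative combination of $\nabla r$ and $\nabla(\sin r\sin\varphi)$. Both have nonnegative outward components on the free sides. The first does so by convexity, and the second because neither base angle is obtuse. So $z$ is a positive supersolution, and the bound follows.

Let $|CF|>\pi/2$, and write $V=\{r<\rho(\varphi)\}$ and $g=\cot\rho$. Convexity gives $g''+g\ge0$ as a measure. Also $g(0)<0$ and $g'(0)\ge0$. Thus $g$ is convex and nondecreasing up to its first zero $\varphi_0$, if there is one. Beyond it,
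\[
 g'(\varphi)=g'(\varphi_0)\cos(\varphi-\varphi_0)+\int_{\varphi_0}^\varphi\cos(\varphi-\psi)\,d(g''+g)(\psi)\ge0 .
\]
So $\rho$ is nonincreasing. With $t=-\cos r$, the area element is $dt\,d\varphi$ and $V=\{0<\varphi<\beta x(t)\}$, where $x\le1$ is nonincreasing. Put $y(t)=\int_{-1}^tx$, so that $(1+t)x\le y\le1$.

Let $u$ vanish near the base. Use $\int u_\varphi^2\,d\varphi\ge\nu^2x^{-2}\int u^2\,d\varphi$ and
\[
 (1-t^2)u_t^2\ge\nu(1-y)(u^2)_t-\frac{\nu^2(1-y)^2}{1-t^2}u^2 .
\]
Integrate by parts in $t$. The boundary term is nonnegative, so
\[
 \int_V|\nabla u|^2\ge\int_V\Bigl[\nu x+\nu^2\,\frac{x^{-2}-1+y(2-y)}{1-t^2}\Bigr]u^2 .
\]
Now $y(2-y)\ge x(1-t^2)$ and $x^{-2}-1\ge2(1-x)$. Since $\nu>1$, the bracket is at least $\nu x+\nu^2(2-x)\ge\nu+\nu^2$.
\end{proof}

\subsection{Minimizing over cells}

\begin{proof}[Proof of Proposition~\ref{cells}]
Put
\[
 J(V)=|V|-a\gamma(V)=(1-aK)|V|+a(\beta_C+\beta_F-\pi),\qquad J_*=J+a(\pi/2-\beta_F)_+ .
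\]
Cells with $J\le-b$ satisfy the angle conditions of Lemma~\ref{compact} with $\delta=b/a$. Both $J$ and $J_*$ are lower semicontinuous in that lemma.

(i) Suppose $J(V)\le-2b$. Minimize $J$ over cells with the same base, no more sides, and $\mu\le\lambda$. By Lemma~\ref{index}, every minimizer is a triangle. By Proposition~\ref{wedge}(i), the isosceles triangle with the same apex angle and area has $\mu\le\lambda$. Its base angles are acute, so its halves are right triangles, and \eqref{H} shows that the minimum is at least $-2b$. Hence $J(V)=-2b$, and $V$ is a minimizer and thus a triangle. The halves give equality in \eqref{H} and have $\mu=\lambda$. Strictness in Proposition~\ref{wedge}(i) shows that $V$ is isosceles.

(ii) We prove $J_*(V)\ge-b$ for every cell with $\mu(V)\le\lambda$, assuming $|CF|\le\pi/2$ if $K=1$. Suppose $J_*(V)<-b$, and let first $\beta_F\le\pi/2$. Then $J_*=(1-aK)|V|+a(\beta_C-\pi/2)$.

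If $K=1$, write $\lambda=\nu(\nu+1)$ with $\nu>1$ and put $\beta_\lambda=\pi/(2\nu)$. The half-lune $T(\pi/2,\beta_\lambda)$ has area $\beta_\lambda$ and $\mu=\lambda$. By \eqref{H} we can choose $\beta'<\beta_\lambda$ with $J_*(V)<\beta'-a\pi/2$. Since $|CF|\le\pi/2$ gives $|V|\le\beta_C$, we get $|V|<\beta'$.

Minimize $J_*+\eta|CF|$ over cells with at most one more side than $V$, with $\beta_F\le\pi/2$ and $\mu\le\lambda$, and with area at most $\beta'$ if $K=1$. Take $\eta>0$ so small that the value at $V$ is less than $-b$, and less than $\beta'-a\pi/2$ if $K=1$. The term $\eta|CF|$ bounds the base lengths. A lune with $\mu\le\lambda$ has area at least $2\beta_\lambda$. So Lemma~\ref{compact} gives a minimizing cell $V'$. If $K=1$, Lemma~\ref{lune} shows that its angle $\beta_C$ is at least $\beta_\lambda$. Since $(1-a)|V'|+a\beta_C<\beta'$, we have
\begin{equation}\label{inactive}
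 |V'|<\beta'<\beta_C ,
\end{equation}
and the area constraint is inactive.

By Lemma~\ref{index}, $V'$ is a triangle. If its angle at $F$ were acute, we could cut off a small tip at $F$ by a perpendicular to the base. The form $Q$ of the ground state is positive on a small tip, so the rest would have $\mu\le\lambda$ and a smaller value of the functional. Thus $\beta_F=\pi/2$. The apex angle $\pi/2-\beta_C+K|V'|$ is acute, by \eqref{inactive} if $K=1$. So $V'$ is a right triangle that violates \eqref{H}.

Now let $\beta_F>\pi/2$. Minimize $J_*$ over cells with the same base, no more sides, and $\mu\le\lambda$. By the first case, a minimizer has $\beta_F>\pi/2$. By Lemma~\ref{index} it is a triangle. Its apex angle is acute: for $K=1$, use $\cos\gamma=-\cos\beta_C\cos\beta_F+\sin\beta_C\sin\beta_F\cos|CF|$. Proposition~\ref{wedge}(ii) now contradicts \eqref{H}.

If $\mu(V)<\lambda$, rotate the free side at $C$ slightly into $V$. This lowers $J$ and keeps $\mu\le\lambda$, which proves strictness.
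\end{proof}

\section{Supporting lines for the triangle area}\label{sec:support}

\begin{proposition}[Supporting line]\label{support}
Let $R$ be a regular $n$-gon with $n\ge4$, and let $\lambda=\lambda_1(R)$. There are $a,b>0$ with $aK<1$ such that \eqref{H} holds, with equality exactly for $T_R$.
\end{proposition}

\subsection{The convex envelope}

\noindent\textit{Proof.}
The eigenvalue of $T(\theta,h)$ decreases strictly in $h$. It also decreases strictly in $\theta$: stretching the ground state in $\varphi$ lowers its Rayleigh quotient, and $\rho$ is increasing. The ground state is nondecreasing in $\varphi$, by monotone rearrangement on circular arcs \cite{Ka} and uniqueness.

Let $\mathcal A(\theta)$ be the least area of a right triangle with apex angle $\theta$ and $\mu\le\lambda$. Put $\mathcal A(\theta)=\infty$ if there is none, and $\mathcal A(0)=0$. Such triangles have altitudes bounded below. Their areas are continuous in $(\theta,h)$, and $\mu$ is lower semicontinuous. This remains true as a vertex becomes ideal, since the Poincar\'e inequality across the thin end prevents loss of mass. Thus $\mathcal A$ is lower semicontinuous on $[0,\pi/2]$. It is finite at $\pi/n$ and slightly beyond. Let $a\theta-b$ be a supporting line at $\pi/n$ for the convex envelope of $\mathcal A$. Then \eqref{H} holds, and the line touches the graph of $\mathcal A$ at points $\theta_1\le\pi/n\le\theta_2$.

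Let $2\pi a_*$ be the area of the disk with first eigenvalue $\lambda$. Taking $h$ equal to its radius gives $\limsup_{\theta\to0}\mathcal A(\theta)/\theta\le a_*$. On the other hand, stretch the ground state of a right triangle with $\mu\le\lambda$ to the angle $\pi$, and reflect it. This gives a domain of area $2\pi|T|/\theta$ with $\lambda_1<\lambda$. Disks minimize $\lambda_1$ at given area \cite{Ch}, so $\mathcal A(\theta)>a_*\theta$ for $\theta>0$.

Now $b\ge0$ because $\mathcal A(0)=0$. If $b=0$, then $a\le a_*$, contrary to $\mathcal A(\theta_2)=a\theta_2$. Hence $b>0$, $\theta_1>0$ and $a>0$.

Let $T_i=T(\theta_i,h_i)$ be the triangles of contact. Denote their boundary radii by $\rho_i$, their hypotenuses by $c_i$, their base angles at the hypotenuse by $\beta_i$, and their ground states by $u_i$, with $u_i(O)=1$. Both have $\mu=\lambda$. If $c_1<\infty$, applying \eqref{H} to $T(\theta_1+\varepsilon,h_1)$ gives
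\begin{equation}\label{slope}
 a\le\int_0^{c_1}\sn r\,dr .
\end{equation}
For $K=1$ we have $c_1<\pi/2$, so $a<1$. Thus Proposition~\ref{cells} applies. It remains to show that there cannot be two contact points $\theta_1<\theta_2$ with $\theta_1\le\pi/4$. Suppose there are.

\subsection{Ordering two ground states}

Monotonicity gives $h_2<h_1$. We also have $c_1<c_2$. Otherwise, place the hypotenuses on the same ray. The part of $T_2$ with $\varphi>\theta_2-\theta_1$ is then a proper subdomain of $T_1$. On it $Q(u_2)\le0$, by Green's formula and $\partial_\varphi u_2\ge0$. This contradicts $\mu(T_1)=\lambda$.

Extend $u_i$ by zero beyond the base. We claim that
\begin{equation}\label{order}
 u_2(r,0)\le u_1(r,\varphi)\le u_2(r,\theta_2)\qquad(0\le\varphi\le\theta_1).
\end{equation}
Superpose the triangles with a common apex, first with their altitudes on a common ray and then with their hypotenuses on a common ray. On $T_1\cap T_2$, the field
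\[
 \Xi=u_1\nabla u_2-u_2\nabla u_1=u_1^2\nabla(u_2/u_1)
\]
is divergence free and is tangent to the common side. Let $\psi$ be its stream function, equal to the flux in the direction of increasing $r$ through an arc that starts on the common side. Then $\operatorname{div}(u_1^{-2}\nabla\psi)=0$.

Follow the rest of the boundary from the outer end of the common side back to $O$. In the first position, the outward flux is nonpositive on the base of $T_2$, and then nonnegative on the hypotenuse of $T_1$. In the second position, it is nonnegative on the base of $T_1$, and then nonpositive on the base of $T_2$, if that is met, and on the altitude of $T_1$. The total flux is zero. So $\psi\le0$ on the boundary in the first position and $\psi\ge0$ in the second. By the maximum principle these signs hold inside. Hence $u_2/u_1$ is nonincreasing along the common altitude and nondecreasing along the common hypotenuse. As $u_1$ is nondecreasing in $\varphi$, this proves \eqref{order}.

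\subsection{Inserting one side}

Since $h_2<c_1<c_2$, there is $\varphi_*\in(0,\theta_2)$ with $\rho_2(\varphi_*)=c_1$. Extend $u_1$ and $\rho_1$ to all real $\varphi$ by repeated reflection, and shift them so that a hypotenuse lies at $\varphi_*$. Call the results $g$ and $\tilde\rho$. They have period $2\theta_1$. Along a line at distance $h$ from $O$, the function $t=\tn\rho$ satisfies $|t'|=t(t^2/\tn^2h-1)^{1/2}$. Since $h_2<h_1$, both one-sided derivatives of $\rho_2-\tilde\rho$ are positive at any zero. So $\rho_2<\tilde\rho$ before $\varphi_*$ and $\rho_2>\tilde\rho$ after it.

Put $\Theta=\theta_2+2\theta_1\le\pi$. In the $(r,\varphi)$ half-plane let
\[
 D=\{\varphi\le0\}\cup\{0<\varphi<\theta_2,\ u_2<g\},
\]
and let $D'$ be its shift by $2\theta_1$. Then $D\subset D'$, because $u_2$ is nondecreasing in $\varphi$. For $0<\varphi<\Theta$ define
\[
 U=u_2(r,\varphi)\ \text{ on }D,\qquad U=g\ \text{ on }D'\setminus D,\qquad U=u_2(r,\varphi-2\theta_1)\ \text{ off }D'.
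\]
Extend $u_2$ as a constant in $\varphi$ outside $[0,\theta_2]$. By \eqref{order}, $U$ is the median of the three displayed functions, so it is locally Lipschitz. The set $D'\setminus D$ meets each orbit of the shift exactly once. Therefore $W=\{U>0\}$ satisfies
\begin{equation}\label{hybrid}
 Q_W(U)=Q_{T_2}(u_2)+2Q_{T_1}(u_1)=0,\qquad |W|=|T_2|+2|T_1|=a\Theta-3b .
\end{equation}

By the single crossing of $\rho_2$ and $\tilde\rho$, the set $W$ is a polygon $OFXYC$. It is obtained by opening $T_2$ along the ray $\varphi=\varphi_*$ and inserting an isosceles triangle $OXY$ made of two copies of $T_1$. Its angle at $F$ is right, and its angle at $X$ is convex. Its angle at $Y$ is $\pi+\kappa$, where $\kappa=\beta_1-\arcsin(\sn h_2/\sn c_1)\in(0,\beta_1)$.

Give $W$ the base $FXYC$. The function $U$ is not an eigenfunction. Indeed, it equals $u_2$ near the open side $FX$, so analyticity would give $U=u_2$ on $W\cap T_2$. But $U$ vanishes on $XY$, and $u_2$ is positive on that side near $X$. Hence \eqref{hybrid} gives
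\begin{equation}\label{strict}
 \mu(W)<\lambda .
\end{equation}

\subsection{Cutting the new polygon into three pieces}

For a cell or a bent triangle put $S(V)=a\gamma(V)-b-|V|$, where the opening of a bent triangle is its apex angle. Thus $S(T_1)=S(T_2)=0$.

Cut $W$ along the perpendicular to $XY$ at a point $E$. Move $E$ from the midpoint of $XY$ to $Y$. Then rotate the cut about $E=Y$ until it is perpendicular to $YC$. The cut ends at a point $O'$ of $OC$. Let $V_3$ be the piece containing $C$, with apex $O'$. Initially $V_3$ consists of $T_1$ and the part of $T_2$ with $\varphi>\varphi_*$, where $\rho_2>c_1$. So $S(V_3)<0$ by \eqref{slope}. At the end, $V_3$ is a right triangle with base angle $\beta_2$ and less area than $T_2$. So $S(V_3)>0$, by \eqref{GB} and $aK<1$. Stop where $S(V_3)=0$.

Gauss--Bonnet gives $\gamma(V_3)=\pi/2-\beta_2-\kappa'+K|V_3|$ with $0<\kappa'\le\kappa$. Comparing $S(V_3)=0$ with $S(T_2)=0$, we find $|V_3|<|T_2|$ and $\gamma(V_3)<\theta_2\le\pi/2$. The distance from $O'$ increases along the base from $E$ to $C$, and $O'\ne O$. So $V_3$ is a bent triangle or a triangle as in Proposition~\ref{wedge}(ii). That proposition and \eqref{H} give $\mu(V_3)\ge\lambda$. If $C$ is ideal, replace it by finite points of $O'C$ tending to $C$. The resulting domains have $S>0$ and exhaust $V_3$, so the same bound holds.

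The remaining polygon $OFXEO'$ is convex, since $\Theta\le\pi$. A chord from $X$ divides it into cells $V_1$ and $V_2$ with bases $XF$ and $XE$. Their angles at $F$ and $E$ lie in $[\pi/2,\pi/2+\kappa]$. The three openings add up to $\Theta$, so $S(V_1)+S(V_2)=0$ by \eqref{hybrid}. When either cell collapses onto its base, its value of $S$ tends to a limit that is at least
\[
 a(\pi/2-\kappa)-b>a(\pi/2-\beta_1)-b=(1-aK)|T_1|>0 .
\]
So some chord gives $S(V_1)=S(V_2)=0$. If $K=1$, both bases are shorter than $\pi/2$, since $|XF|<c_1$ and $\tan(|XY|/2)=\sin h_1\tan\theta_1<1$. Proposition~\ref{cells}(ii) gives $\mu(V_1),\mu(V_2)\ge\lambda$.

Summing over the three pieces yields $\mu(W)\ge\lambda$, contrary to \eqref{strict}. Thus $\pi/n$ is the only contact point.\qed

\section{A partition of a simple polygon}\label{sec:partition}

In the Euclidean plane the next lemma is proved, for a restricted range of $b_0$, in \cite[Lemma 5.1]{Li}; see also \cite{BBF,W1}. That proof uses the convex hull, which a spherical polygon need not have. We take from Wang \cite{W1} the idea of cutting inside the polygon while preserving inequality \eqref{adm} below.

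\begin{lemma}[Partition into cells]\label{partition}
Let $P$ be a simple polygon with $k$ sides. Suppose $b_0>0$, $c>\max(K,0)$ and $kb_0+c|P|=2\pi$. Then $P$ has a finite partition, up to boundaries, into cells $V_j$ with bases on $\partial P$ and $\gamma(V_j)\ge b_0+c|V_j|$.
\end{lemma}

\begin{proof}
A \emph{piece} is a polygonal Jordan domain $W\subset P$ whose boundary consists of two chains with common ends $A,B$. The \emph{fixed} chain has $m\ge1$ segments, each contained in a side of $P$. The \emph{free} chain has interior angles at most $\pi$ at its inner vertices. Let $\gamma(W)$ be $\pi$ minus the sum of the exterior angles at these vertices. The piece is \emph{admissible} if
\begin{equation}\label{adm}
 \gamma(W)\ge\delta(W):=mb_0+c|W| .
\end{equation}
If $W$ is admissible and $m=1$, the angles at $A$ and $B$ sum to $\pi-\gamma(W)+K|W|<\pi$, so $W$ is a cell of the required kind. A \emph{pocket} of an admissible piece $W$ is a subdomain bounded by one segment and by part of the fixed chain. It has opening $\pi\ge\delta(W)$, so it is admissible.

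\emph{The first cuts.} Triangulate $P$ by diagonals. The usual induction also works on the sphere, with diagonals shorter than $\pi$. Indeed, area less than $2\pi$ gives a convex vertex, and the triangle formed with its two neighbors lies in a projective chart.

The values of $\delta$ on the two sides of a diagonal sum to $2\pi$. Direct each edge of the dual tree towards a side with $\delta\ge\pi$, and choose a sink. This is a triangle with vertices $v_i$ and opposite edges $e_i$, such that the part of $P$ beyond each $e_i$ has $\delta\le\pi$. If $e_i$ is a side of $P$, that part is empty and we assign it $\delta=b_0<\pi$.

For a point $O$ of the closed triangle other than a vertex, let $W_i$ consist of the part beyond $e_i$ and the triangle spanned by $O$ and $e_i$. Its opening is its angle at $O$. Both $\sum\gamma(W_i)$ and $\sum\delta(W_i)$ equal $2\pi$. So the closures of the three sets $\{O:\gamma(W_i)\ge\delta(W_i)\}$ cover the triangle, and the $i$th contains $e_i$. By the covering form of Sperner's lemma they have a common point. If it is not a vertex, the nonempty $W_i$ are admissible. If it is $v_i$, then $W_i$ contains the whole triangle and is admissible by continuity. The nonempty parts beyond the other two edges have opening $\pi$ and are admissible too.

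It remains to divide an admissible piece with $m\ge2$ into simpler admissible pieces. We use induction on $m$, and then on the number of ends at which the angle is at least $\pi$.

\emph{An end with angle at least $\pi$.} If the angle at $A$ equals $\pi$, transfer the first fixed segment to the free chain. If it exceeds $\pi$, prolong the first free segment beyond $A$ until it meets $\partial W$. It cannot meet the free chain. For then Gauss--Bonnet would give $K|W'|>\gamma(W)$ for the enclosed region $W'\subset W$, contrary to \eqref{adm}. So it cuts off a pocket, and the rest is an admissible piece with the same opening. If the cut ends at a vertex, both pieces have fewer fixed segments. Otherwise both have at most $m$, and both have fewer ends with angle at least $\pi$.

\emph{Both ends with angle less than $\pi$.} Let $YB$ be the last fixed segment. Rotate it about $Y$ into $W$, letting its other end $X$ slide along the free chain from $B$ towards $A$. The chord $YX$ divides $W$ into pieces $W_A$ and $W_B$, containing $A$ and $B$, and both $\gamma$ and $\delta$ are additive. On the sphere the chord never becomes longer than $\pi$, since $X$ stays at the antipode of $Y$ if it gets there. So $W_A$ shrinks.

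If $W_A$ is admissible at the start, transfer $YB$ to the free chain. Otherwise rotate until $W_A$ becomes admissible, or $X$ reaches $A$, or the chord meets another vertex of the fixed chain. Until then $W_B$ is admissible by additivity, and by continuity it is admissible when we stop. If only the first event occurs, we are done. If $X=A$, then $W\setminus\overline{W_B}$ consists of pockets.

In the remaining case, let $Y'$ be the vertex of the fixed chain on the chord that is nearest to $X$. Then $W\setminus\overline{W_B}$ consists of pockets and of the piece containing $A$ cut off by $Y'X$. If that piece is admissible, we are done. If not, discard the cut and resume with the chord $Y'X$ of $W$, rotating about $Y'$. The pivot has moved towards $A$ along the fixed chain, so the process ends. Every resulting piece has fewer than $m$ fixed segments.
\end{proof}

\section{Applications}

The cone in $\mathbb R^3$ over a spherical polygon $P$ carries a positive homogeneous harmonic function that vanishes on its boundary. Its degree $\alpha>0$ is given by $\alpha(\alpha+1)=\lambda_1(P)$. This is the leading exponent of solutions of the Dirichlet problem at a polyhedral vertex. Theorem~\ref{main} with $K=1$ gives the following statement.

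\begin{corollary}[Polyhedral cones]
Among cones over simple spherical polygons, with at most $n$ faces and a given solid angle less than $2\pi$, the regular $n$-sided cone uniquely minimizes $\alpha$, up to congruence.
\end{corollary}

All ideal hyperbolic $n$-gons have area $(n-2)\pi$.

\begin{corollary}[Ideal polygons]
The regular ideal $n$-gon $R_\infty$ minimizes the bottom of the Dirichlet spectrum among ideal hyperbolic $n$-gons.
\end{corollary}

\begin{proof}
A compactly supported test function in an ideal $n$-gon is supported in a bounded $n$-gon $P$. The regular $n$-gon $R$ of area $|P|$ fits inside $R_\infty$. So the Rayleigh quotient is at least $\lambda_1(P)\ge\lambda_1(R)\ge\lambda_1(R_\infty)$.
\end{proof}

\section{Concluding remarks}

On the sphere, Theorem~\ref{main} covers every area attained by a convex regular polygon. At area $2\pi$ the regular polygon becomes a hemisphere, and \eqref{FK} is the classical Faber--Krahn inequality. For larger areas the natural candidate is the complement of a regular polygon. We have not proved that case, and the condition $aK<1$ on which our argument depends is lost there. As the area tends to $4\pi$, the question formally becomes the capacity theorem of Solynin and Zalgaller \cite{SZ}. We have also not treated the problem, posed in \cite{W1}, in which only the convex vertices are counted.

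\appendix
\section{The triangular case}\label{app}

The reflection argument of \cite{FV} works in $\mathbb M$. Let $u$ be the Dirichlet ground state of a triangle $OCF$ with $|OC|>|OF|$. The perpendicular bisector of $CF$ cuts off a triangle at $C$. By convexity, the reflection $\sigma$ in the bisector maps this small triangle into $OCF$. On its boundary, $u\circ\sigma-u$ is nonnegative and not identically zero. Its first eigenvalue exceeds that of $OCF$, so $u\circ\sigma>u$ inside it. Hopf's lemma gives $|\nabla u(\sigma x)|>|\nabla u(x)|$ on the open half of $CF$ next to $C$.

As in the proof of Proposition~\ref{wedge}, $\lambda_1$ strictly decreases when we shorten $OC$ at fixed area and fixed angle at $O$, until $|OC|=|OF|$. The area determines the angle sum, so this replaces the angles at $C$ and $F$ by their mean. Apply this repeatedly to the largest and smallest angles. The triangles converge to the equilateral triangle of the same area. By continuity, its eigenvalue is strictly less than that of any other triangle of that area.\qed

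\end{document}
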